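# Posted Prices on Matroids: The Hill–Kertz Constant in Large Markets and 0.7389 in All Markets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study sequential posted-price (SPP) mechanisms for buyers with independent, non-identical values under an arbitrary matroid constraint. The best known approximation factors for this problem are $1-1/e$ with fixed prices and about $1-1/e+10^{-6}$ with adaptive prices. No factor above the Hill–Kertz constant $\Gamma_\star\approx0.7454$ is possible, even for one item. We show that $\Gamma_\star$ is the tight factor for matroids in large markets: if the optimal mechanism serves each buyer with probability at most $\eta$, fixed prices earn a $(1-9\eta)\Gamma_\star$ fraction of the optimal revenue. Without any assumption on the market, they earn a fraction $\Gamma_0\approx0.7389$. The same factors hold for the free-order matroid prophet inequality. Both results rest on a new inequality for the expected rank of a thinned Poisson sample, for which rank one is the worst case.

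## 1. Introduction

The revenue-optimal mechanism of Myerson (1981) collects all bids and compares them through ironed virtual values. An SPP mechanism asks much less of the buyers. It fixes one price for each of them, visits them in decreasing order of price, and makes an offer whenever serving the buyer is still feasible. How much revenue does this simplicity cost?

For one item the answer is nearly known. The factor cannot exceed $\Gamma_\star\approx0.74544$, defined by

$$\int_0^1\frac{dz}{1/\Gamma_\star-1+z(1-\ln z)}=1, \tag{1}$$

and Peng and Tang (2026) attain $0.745$. For matroids, Yan (2011) obtained $1-1/e$. Beyhaghi et al. (2021) improved on the correlation-gap bounds for uniform and partition matroids and asked whether $1-1/e$ can be beaten in general. Behind their question is a larger one: is a matroid any harder than a single item? We prove that in large markets it is not, and that in any market the difference is less than $0.007$.

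| Setting (any matroid) | This paper | Prior bound, fixed prices | Prior bound, adaptive prices | Upper bound |
|---|---|---|---|---|
| Each buyer served with probability $\le\eta$ | $(1-9\eta)\Gamma_\star$ | $0.6321$ | $0.6321+10^{-6}$ | $\Gamma_\star$ as $\eta\to0$ |
| Arbitrary buyers | $\Gamma_0\approx0.7389$ | $0.6321$ | $0.6321+10^{-6}$ | $\Gamma_\star$ |

*Table 1. Approximation factors. The prior bounds are from Yan (2011) and Esfandiari and Hajiaghayi (2026).*

**Large markets.** Theorem 1 gives the tight constant. It places no restriction on the matroid, and the distributions may be irregular and unrelated to each other.

**Arbitrary markets.** Theorem 2 gives $\Gamma_0$, the best single-item factor with a published computer-free proof. This exceeds the upper bound of $0.7235$ for random arrival order with one item (Giambartolomei et al. 2023). We do not close the remaining gap between $\Gamma_0$ and $\Gamma_\star$, and we make no claim about running time.

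**Technique.** The correlation gap compares prices with the ex-ante relaxation, against which $1-1/e$ is tight. To do better, one must show that whenever the optimal mechanism comes closer to this relaxation than it can in rank one, buyers also block each other less often. Theorem 3 makes this trade-off exact. We prove it by induction on the rank, contracting a carefully chosen element of an extremal counterexample.

**Organization.** Section 2 reviews related work and Section 3 gives the model. Section 4 derives the pricing results from Theorem 3, which is proved in Section 5. The appendix contains the calculus lemmas.

## 2. Related Work

Chawla et al. (2010) initiated the study of SPP mechanisms for matroids. Yan (2011) observed that ordering buyers by price runs the greedy algorithm on those willing to buy, and we use this observation. Correa et al. (2019) showed that pricing guarantees and prophet inequalities are equivalent.

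### 2.1 Free-order prophet inequalities

The constant $\Gamma_\star$ is due to Hill and Kertz (1982) and Kertz (1986). Correa et al. (2021) attained it for i.i.d. values. Liu et al. (2021) attained it in the limit for one item and small non-identical variables. For arbitrary variables and one item, Peng and Tang (2022) obtained $0.7251$ and Bubna and Chiplunkar (2023) obtained $0.7258$.

The closest work is Peng and Tang (2026), who analyze single-item algorithms through *allocation kernels*. Their baseline kernel $K_0$ gives $\Gamma_0$ analytically, and a perturbation of it gives $0.745$ with computer assistance. The random thresholds of Section 4 are those of $K_0$, and Theorem 2 uses their bound on its load. Our contribution is that this kernel remains feasible on every matroid.

For matroids, Kleinberg and Weinberg (2012) obtained $1/2$ in adversarial order, and Ehsani et al. (2018) obtained $1-1/e$ in random order. Esfandiari and Hajiaghayi (2026) improved the latter by about $10^{-6}$ and obtained $0.6767$ for i.i.d. values. Like them, we use the concavity of Poisson-rounded rank (Dughmi et al. 2011).

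## 3. Model

There are $n$ buyers with independent nonnegative values of finite mean. The served set must be independent in a matroid $\mathcal M$ on $[n]$. We write $\mathsf{SPP}$ for the supremum of the expected revenue of an SPP mechanism over deterministic price vectors, and $\mathsf{Opt}$ for the optimal expected revenue.

In the free-order prophet problem, a gambler inspects the values in an order of her choice and irrevocably selects an independent set. The benchmark is the expected maximum weight of an independent set.

### 3.1 Benchmark

Represent buyer $i$ by a uniform quantile $U_i$, with small quantiles corresponding to high values. In both problems the benchmark equals

$$\sum_i\int_0^1 v_i(q)\,g_i(q)\,dq. \tag{2}$$

Here $v_i\ge0$ is nonincreasing. It is the value in the prophet problem and the positive part of the ironed virtual value in the revenue problem. The function $g_i(q)$ is the probability that an optimal rule serves $i$ given $U_i=q$. We may take $g_i$ nonincreasing and zero where $v_i=0$. The market is *$\eta$-small* if some optimal rule has $\int_0^1g_i\le\eta$ for all $i$.

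### 3.2 Definitions and Notation

**Expected rank.** For $\lambda\in[0,\infty]^n$, let $P(\lambda)$ contain each $i$ independently with probability $1-e^{-\lambda_i}$. Let $f(\lambda)$ be its expected rank. Then $\partial_if(\lambda)=\Pr[i\notin\operatorname{span}P(\lambda)]$, which we call the *availability* of $i$.

Contractions keep the ground set, so contracted elements become loops. For a nonloop $j$,

$$f_{\mathcal M/j}=f-1+\partial_jf. \tag{3}$$

The function $f$ is concave (Dughmi et al. 2011). Hence, with $f^*(p)=\sup_{\lambda\ge0}\{f(\lambda)-p\cdot\lambda\}$,

$$f(y)=\min_{p\in[0,1]^n}\{f^*(p)+p\cdot y\},\quad\text{attained at }p=\nabla f(y). \tag{4}$$

**The single-item flow.** Fix $0<\Gamma\le3/4$. Put
$$\varphi(z)=1-z+z\ln z,\qquad G(z)=1-\Gamma\varphi(z)\qquad(0\le z\le1),$$
and set $G(z)=1-\Gamma$ for $z<0$. On $[0,1]$, $G$ is increasing and concave. Let $Z_g(t)$ solve $\dot Z=-G(Z)/\Gamma$ with $Z_g(0)=g$. Define

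$$\mu(g,r)=\Gamma\big(g-\max\{Z_g(r),0\}\big),\qquad \mu^+(g,r)=\Gamma\big(g-Z_g(r)\big)=\int_0^rG(Z_g(t))\,dt,$$

$$V(g,p)=\max_{r\ge0}\{\mu(g,r)-pr\}=\Gamma\int_0^g\Big(1-\frac p{G(v)}\Big)^+dv. \tag{5}$$

Let $\zeta(p)=G^{-1}(p)$ for $p>1-\Gamma$, and $\zeta(p)=0$ otherwise. The maximum in (5) is attained when $Z_g$ reaches $\zeta(p)$, or at $r=0$ if $g\le\zeta(p)$. The function $V$ is convex in $g$.

**Plans.** A *plan* is a finite list of blocks $(k_b,x_b)$ with $k_b\in[n]$ and $x_b\in[0,\infty]$. Starting from $\lambda=0$, block $b$ raises $\lambda_{k_b}$ by $x_b$ at unit speed. Each instant of this process is a *piece*. A piece has an element $k$ and an availability $g=\partial_kf(\lambda)$, evaluated at the current $\lambda$. An integral without limits is taken over all pieces of the plan.

## 4. SPP Mechanisms in Matroid Settings

**Theorem 1 (Large markets).** *For every matroid and every $\eta$-small market, $\mathsf{SPP}\ge(1-9\eta)\Gamma_\star\cdot\mathsf{Opt}$. The same factor holds for the free-order prophet problem. The constant $\Gamma_\star$ cannot be improved as $\eta\to0$.*

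**Theorem 2 (Arbitrary markets).** *For every matroid and all independent values, $\mathsf{SPP}\ge\Gamma_0\cdot\mathsf{Opt}$, where $\Gamma_0\approx0.7389$. The same factor holds for the free-order prophet problem.*

Both follow from the next inequality, proved in Section 5.

**Theorem 3 (Thinning inequality).** *Let $\Gamma\le3/4$. For every matroid, every plan and every $p\in[0,1]^n$,*
$$\int V(g,p_k)\le f^*(p).$$

By (4), this has the following meaning. Give each piece a weight $r\ge0$, and let $y_k$ be the total weight of the pieces of element $k$. Then $f(y)\ge\int\mu(g,r)$.

### 4.1 From the thinning inequality to prices

Fix a buyer, drop the index $i$, and put $\hat g(\xi)=e^{-\xi}g(1-e^{-\xi})$. Define

$$A(z)=\int_0^1(g(q)-z)^+dq,\qquad \hat A(z)=\int_0^\infty(\hat g(\xi)-z)^+d\xi,\qquad Y(z)=\Gamma\int_z^1\frac{-d\hat A}{G}.$$

Let $\theta(z)=\min\{\theta\ge0:A(\theta)\le\hat A(z)\}$. Since $\hat A\le A$ and $\hat A(0)=A(0)$, the function $\theta$ is continuous and nondecreasing, with $\theta(0)=0$ and $A(\theta(z))=\hat A(z)$. The buyer's *load* is

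$$\operatorname{load}(g)=\Gamma\int_0^1\frac{e^{-Y(z)}}{G(z)}\,d\theta(z). \tag{6}$$

**Lemma 1.** *For all $z\in[0,1]^n$, we have $f(Y_1(z_1),\dots,Y_n(z_n))\ge\Gamma\sum_i\hat A_i(z_i)$.*

*Proof.* Let $y_i=Y_i(z_i)$ and $p=\nabla f(y)$. Where $\hat g_i>z_i$, take $r=\Gamma\int_{z_i}^{\hat g_i}dv/G(v)$, and elsewhere take $r=0$. Then $\int r\,d\xi=y_i$ and $\mu(\hat g_i,r)=\Gamma(\hat g_i-z_i)^+$. So $\Gamma\hat A_i(z_i)\le p_iy_i+\int V(\hat g_i,p_i)\,d\xi$. By (4), it suffices to show that $\sum_i\int V(\hat g_i,p_i)\,d\xi\le f^*(p)$.

Let $h_i\le\hat g_i$ be a nonincreasing step function with finitely many steps and bounded support. On its support, let $g\mapsto\psi_i(\xi)g-c_i(\xi)$ be the tangent to $V(\cdot,p_i)$ at $h_i(\xi)$. Elsewhere put $\psi_i=c_i=0$. Then $\psi_i$ is nonnegative and nonincreasing.

Give buyer $i$ the weight $\psi_i(-\ln(1-U_i))$. The rule behind the $g_i$ collects expected weight $\sum_i\int\psi_i\hat g_i\,d\xi$. The greedy algorithm collects $\int\psi g$, integrated over the plan that lists all the steps in decreasing order of $\psi$. Greedy is optimal, so
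$$\sum_i\int V(h_i,p_i)\,d\xi\le\sum_i\int(\psi_i\hat g_i-c_i)\,d\xi\le\int(\psi g-c)\le\int V(g,p_k)\le f^*(p).$$
Now let $h_i\uparrow\hat g_i$. ∎

**Lemma 2.** *If $\Gamma\le3/4$ and every buyer has load at most $1$, then fixed prices (or thresholds) in a fixed order obtain a $\Gamma$ fraction of the benchmark.*

*Proof.* Independently for each buyer, draw $z$ from the measure $\Gamma e^{-Y}d\theta/G$ in (6). With the remaining probability, skip the buyer. Let $Q(z)$ be the length of $\{q:g(q)>\theta(z)\}$, and call the buyer *willing* if $U\le Q(z)$.

Since $d\hat A=-Q\,d\theta$, the probability that the buyer is willing and has drawn at least $z$ is $1-e^{-Y(z)}$. Put $R(q)=\int_0^qv$ and $w(z)=R(Q(z))/Q(z)$. The weight $w$ is nondecreasing in $z$.

Visit the buyers in decreasing order of $w$, and accept each willing buyer when feasible. This finds a maximum-weight independent set of willing buyers, and an accepted buyer contributes $w$ in expectation. Let $z_i(s)=\inf\{z:w_i(z)>s\}$, with $\inf\emptyset=1$. By Lemma 1, the expected value is
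$$\int_0^\infty f\big((Y_i(z_i(s)))_i\big)\,ds\ \ge\ \Gamma\sum_i\int_0^\infty\hat A_i(z_i(s))\,ds\ =\ \Gamma\sum_i\int R_i(Q_i)\,d\theta_i\ =\ \Gamma\sum_i\int_0^1v_ig_i\,dq.$$
Fixing the best realization of the draws proves the claim for the prophet problem.

For revenue, $R$ is the ironed revenue curve on the relevant range. Up to an arbitrarily small error, a lottery over two prices sells with probability $Q$ and earns $R(Q)$. Use this lottery for each buyer. For any realized prices, reordering the buyers by price can only increase revenue. Then fix the best realization. ∎

*Proof of Theorem 1.* Assume $\eta<1/9$, since otherwise there is nothing to prove. We have $g(q)\le\eta/q$ and
$$\hat A(z)=\int_0^1\Big(g(q)-\frac z{1-q}\Big)^+dq.$$
Let $z\ge2\eta$. For $q\le\eta/z$ we have $z/(1-q)\le z+2\eta$, and for larger $q$ we have $g(q)<z$. Thus $\hat A(z)\ge A(z+2\eta)$. By monotonicity, $\theta(z)\le z+4\eta$ for every $z$.

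Drop $e^{-Y}$ from (6) and integrate by parts, using $\theta(1)\le1$:
$$\operatorname{load}(g)\le\Gamma\int_0^1\frac{dz}{G(z)}+4\eta\,\Gamma\Big(\frac1{1-\Gamma}-1\Big)\le\Gamma\int_0^1\frac{dz}{G(z)}+9\eta.$$
For $\Gamma=(1-9\eta)\Gamma_\star$, equation (1) bounds the first term by $1-9\eta$. So Lemma 2 applies.

For tightness, one item with $n$ i.i.d. buyers is a $1/n$-small market, and its worst-case ratio tends to $\Gamma_\star$ (Hill and Kertz 1982; Kertz 1986; Correa et al. 2019 for revenue). ∎

*Proof of Theorem 2.* We use the analytic guarantee of Peng and Tang (2026, Section 5) for their kernel $K_0$, in the form given by their single-profile test:

> For $\Gamma=\Gamma_0\approx0.7389$ and every nonincreasing $g:[0,1]\to[0,1]$, the quantity (6) is at most $1$.

In their notation, the area curve is $x\mapsto A(1-x)$. At normalized time $t=\varphi(z)$, their allocation is $B(t)=\hat A(z)$, their survival functions are $S=G(z)$ and $S_i=e^{-Y(z)}$, and their threshold is $1-\theta(z)$. The statement concerns one function $g$ and involves no feasibility constraint. Since $\Gamma_0\le3/4$, Lemma 2 applies. ∎

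## 5. Proof of the Thinning Inequality

We need three calculus lemmas, proved in the appendix. For $\Lambda,\ell\ge0$ and $\nu\ge1$, define

$$s(\Lambda)=\big((1+\Lambda)e^{-\Lambda}\big)^{3/4},\qquad I_\ell(\Lambda)=\frac34\int_0^\Lambda\frac{\min\{1,x/\ell\}}{1+x}\,dx,$$
$$F_\nu(\ell)=\sup_{\Lambda\ge0}\big\{1-s\,e^{-I_\ell}-\nu(1-s)\big\}.$$

The minimum is read as $1$ when $\ell=0$. We also put $F_0\equiv3/4$.

The first lemma bounds what a piece loses when its availability drops by $a$.

**Lemma 3.** *Let $Z_g(r)=z_e\in(0,g]$ and $0<a\le g$. Put $u=\ln(g/z_e)$ and $\sigma=1-G(z_e)/G(g)$. Define $\rho$ by $\mu(g,r)-\mu^+(g-a,r)=\Gamma a(1-\rho)$. Then:*

1. *$\rho\ge e^{-3u/4}$ and $\rho\ge1/4$.*
2. *If $z_e\ge e^{-L}$ with $3/2\le L\le2.28$, then $\rho\ge(1+e^{-L})/4$.*
3. *If $(1-e^{-\ell})(1-g+a)\le1-g$, then $1-\rho\le\nu\sigma+F_\nu(\ell)$ for $\nu=0$ and for all $\nu\ge1$.*

**Lemma 4.** *Let $L>1$ and $z=e^{-L}$. Let $\rho_0$ equal $e^{-1}$, $e^{-9/8}$, $(1+z)/4$ or $1/4$, according as $L$ lies in $(1,\frac43]$, $(\frac43,\frac32]$, $(\frac32,2.28]$ or $(2.28,\infty)$. Then for all $\lambda\ge0$,*
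$$\rho_0(2+\lambda)e^{-\lambda}+z\lambda\ge z(1+L).$$

**Lemma 5.** *Let $0<z<1$, $z\le\gamma_0\le1$ and $\sigma^0(\gamma)=(1-G(z)/G(\gamma))^+$. There is $\nu\in\{0\}\cup[1,\infty)$ such that, for all $\gamma_1\in[0,\gamma_0]$,*
$$\int_{\gamma_1}^{\gamma_0}\big[\nu\sigma^0(\gamma)+F_\nu(\ln(1/\gamma))\big]\,d\gamma\le\int_{\gamma_1}^{\gamma_0}(1-z/\gamma)^+\,d\gamma.$$

*Proof of Theorem 3.* Suppose the theorem fails, and take a counterexample of minimum rank. Delete the loops. From each parallel class keep an element of least price, and relabel the blocks accordingly. This leaves $f^*(p)$ unchanged and does not decrease $\int V$. So we may assume that $\mathcal M$ is simple.

**Step 1: an extremal counterexample.** Keep the list of labels $k_b$ fixed. Maximize $\int V(g,p_k)-f^*(p)$ over the lengths $x_b\in[0,\infty]$ and over $p\in[0,1]^n$. The maximum exists by compactness and upper semicontinuity, and it is positive.

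Going through the blocks in order, cut each block as soon as its availability is at most $\zeta(p_k)$. The removed pieces have value zero and later availabilities only rise, so we still have a maximizer.

For each piece, let $r$ be the time at which $Z_g$ reaches $z_e:=\zeta(p_k)$. Let $y_k$ be the integral of $r$ over the pieces of $k$. It is finite because $r\le\Gamma g/(1-\Gamma)$. Put $W=\int\mu(g,r)$.

For any $p'$ we have $\int V(g,p'_k)\ge W-p'\cdot y$, with equality at $p'=p$. Maximality therefore implies that $p$ minimizes $f^*(p')+p'\cdot y$. By (4),

$$W>f(y),\qquad\text{and}\qquad p_k=\partial_kf(y)\ \text{ whenever }y_k>0. \tag{7}$$

Every element with a nonempty block has $y_k>0$.

**Step 2: the effect of a contraction.** Let $K$ be a flat of rank $m\ge1$. Run the same plan in $\mathcal M/K$, and let $a\ge0$ be the drop in a piece's availability. If $\lambda$ is the endpoint of the plan, then

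$$\int a=f(\lambda)-f_{\mathcal M/K}(\lambda)\le m. \tag{8}$$

The theorem holds for $\mathcal M/K$. With $p'=\nabla f_{\mathcal M/K}(y)$, it gives

$$f_{\mathcal M/K}(y)\ge\int\big[V(g-a,p'_k)+p'_kr\big]. \tag{9}$$

The integrand is always at least $\mu(g-a,r)$. It is at least $\mu^+(g-a,r)$ when $p'_k\ge1-\Gamma$.

As a first application, suppose that $\partial_kf(y)\le1-\Gamma$ for some $k$. Since $\mu(g,r)-\mu(g-a,r)\le\Gamma a$, (8) and (9) give $f_{\mathcal M/k}(y)\ge W-\Gamma$. Then (3) gives $f(y)\ge W$, contradicting (7). Hence every piece has $z_e>0$, and all blocks are finite.

**Step 3: the element to contract.** For a piece, put $\Lambda_e=\ln(1/z_e)$ and $u=\ln(g/z_e)\le\Lambda_e$. Choose a piece that maximizes the score
$$\Lambda_e+\min\{u,1\}.$$
Let $j$ be its element. We may take it to be the first piece of $j$, since $u$ decreases along the pieces of an element. Write $z=e^{-L}$ for its $z_e$ and $u^*$ for its $u$. By (3) and (7),

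$$f(y)=f_{\mathcal M/j}(y)+\Gamma\varphi(z). \tag{10}$$

By the choice of the score, every piece satisfies one of

$$u<1\ \text{ and }\ u\le\tfrac12(L+u^*),\qquad\text{or}\qquad 1\le u\le\Lambda_e\le L-1+\min\{u^*,1\}. \tag{11}$$

In particular $u\le L$ always, and $u\ge1$ implies $z_e\ge z$.

**Step 4: after contracting $j$, every other element has availability above $1-\Gamma$ at $y$.** Suppose not. Starting from $\mathcal M/j$, repeatedly contract a nonloop whose availability at $y$ is at most $1-\Gamma$, until none remains. We reach $\mathcal M/K$ for a flat $K$ of rank $m\ge2$. By (3) and (10),

$$f(y)\ge f_{\mathcal M/K}(y)+\Gamma\big(m-z(1+L)\big). \tag{12}$$

We bound $W-f_{\mathcal M/K}(y)$ piece by piece using (9). A piece inside $K$ has $a=g$ and loses $\Gamma(g-z_e)=\Gamma a(1-e^{-u})$. A piece outside $K$ loses at most $\Gamma a(1-\rho)$, with $\rho$ as in Lemma 3.

If $L\le1$, every piece loses at most $\Gamma a(1-z)$. By (8), the total is at most $\Gamma m(1-z)\le\Gamma(m-z(1+L))$.

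If $L>1$, consider the pieces inside $K$ with $u\ge1$. Let $\lambda$ be their total length and $T$ the integral of $g$ over them. They lose at most $\Gamma(T-z\lambda)$. Their availabilities would only rise if all other pieces were deleted. So, for a Poisson variable $X$ of mean $\lambda$,
$$m-T\ge\mathbb E(m-X)^+\ge(2+\lambda)e^{-\lambda}.$$
By (11) and parts 1 and 2 of Lemma 3, every other piece loses at most $\Gamma a(1-\rho_0)$, with $\rho_0\le e^{-1}$ as in Lemma 4. By (8) and Lemma 4, the total loss is at most
$$\Gamma\big[T-z\lambda+(1-\rho_0)(m-T)\big]\le\Gamma\big[m-z\lambda-\rho_0(2+\lambda)e^{-\lambda}\big]\le\Gamma\big(m-z(1+L)\big).$$

In both cases (12) gives $f(y)\ge W$, a contradiction.

**Step 5: the loss from contracting $j$.** Take $K=\{j\}$. Let $\gamma=\partial_jf(\lambda)$ be the availability of $j$ along the plan. By (3), $a=-\partial_j\partial_kf$, which is also the rate at which the current piece decreases $\gamma$. We can therefore use $\gamma$ as the variable of integration. By (9) and Step 4,
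$$W-f_{\mathcal M/j}(y)\le\Gamma\int B\,d\gamma,$$
where $B=1-z/\gamma$ on the pieces of $j$ and $B=1-\rho$ on all other pieces. In view of (7) and (10), a contradiction follows once we show that

$$\int B\,d\gamma\le\int_0^1(1-z/\gamma)^+d\gamma=\varphi(z). \tag{13}$$

We compare the two sides interval by interval. On the blocks of $j$ they agree.

*Before the first block of $j$.* Here $\gamma$ falls from $1$ to $e^{-\ell_1}$, where $\ell_1=L-u^*$. The average of $z/\gamma$ over this interval is
$$e^{-u^*}\frac{\ell_1}{e^{\ell_1}-1}\le e^{-(L+u^*)/2}.$$
So it suffices that $\rho\ge e^{-(L+u^*)/2}$ for each piece. If $L+u^*\ge3$, this follows from $\rho\ge1/4$. Otherwise (11) gives $u\le\frac23(L+u^*)$, and it follows from $\rho\ge e^{-3u/4}$.

*After a block of $j$.* Suppose a nonempty block of $j$ ends at $\gamma=\gamma_0$. Its length is interior, so the objective of Step 1 is stationary in it. Lengthening the block gains $V(\gamma_0,p_j)$ per unit. It also lowers the availability of each later piece at rate $a$, and $\partial_gV=\Gamma\sigma$ by (5). Hence

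$$\int_{\text{later pieces}}\sigma\,d\gamma=\int_0^{\gamma_0}\sigma^0\,d\gamma. \tag{14}$$

Let $\gamma_1$ be the value of $\gamma$ where the next nonempty block of $j$ starts. If there is none, put $\gamma_1=0$ and set $B=\sigma=0$ on the values of $\gamma$ that the plan does not reach. On the blocks of $j$ we have $\sigma=\sigma^0$. Subtracting (14) for the next block, if there is one, gives

$$\int_{\gamma_1}^{\gamma_0}\sigma\,d\gamma=\int_{\gamma_1}^{\gamma_0}\sigma^0\,d\gamma. \tag{15}$$

Consider a piece of an element $k\ne j$. The events $\{j\in\operatorname{span}P\}$ and $\{k\in\operatorname{span}(P+j)\}$ are increasing, and together they imply $k\in\operatorname{span}P$. Harris's inequality (1960) gives
$$(1-\gamma)(1-g+a)\le1-g.$$
So part 3 of Lemma 3 applies with $\ell=\ln(1/\gamma)$. With $\nu$ from Lemma 5, and using (15),
$$\int_{\gamma_1}^{\gamma_0}B\,d\gamma\le\int_{\gamma_1}^{\gamma_0}(\nu\sigma+F_\nu)\,d\gamma=\int_{\gamma_1}^{\gamma_0}(\nu\sigma^0+F_\nu)\,d\gamma\le\int_{\gamma_1}^{\gamma_0}(1-z/\gamma)^+d\gamma.$$

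Summing over the intervals proves (13). ∎

## Appendix. Other Proofs

### A.1 Proof of Lemma 3

For $t\in[0,r]$, write $Z=Z_g(t)$, $Z'=Z_{g-a}(t)$, $\Lambda=\ln(1/Z)$ and $x=(Z-\max\{Z',0\})/Z\in[0,1]$. At $t=r$ we have $Z-Z'=\rho a$. Since $G'(v)=\Gamma\ln(1/v)$,
$$-\frac d{dt}(Z-Z')=Z\big[x\Lambda+x+(1-x)\ln(1-x)\big]\le(Z-Z')(\Lambda+x).$$
Also $\frac d{dt}\ln G(Z)=-\Lambda$, and $G(Z)\ge Z(1+\Lambda)$. Therefore

$$\rho\ge\exp\Big(-\int_0^r(\Lambda+x)\,dt\Big),\qquad 1-\sigma=\exp\Big(-\int_0^r\Lambda\,dt\Big),\qquad dt\le\frac34\,\frac{d\Lambda}{1+\Lambda}. \tag{16}$$

*Part 1.* Using $x\le1$ in (16) gives $\rho\ge e^{-3u/4}$. Next, define $\Delta$ by $Z_g(\Delta)=g-a$. Then
$$\rho=\int_0^\Delta G(Z_{z_e}(t))\,dt\Big/\int_0^\Delta G(Z_g(t))\,dt\ \ge\ 1-\Gamma\ \ge\ \tfrac14.$$

*Part 2.* The denominator above equals $\Gamma a\le\min\{\Delta,\Gamma\}$, and the integrand of the numerator is nonincreasing. So $\rho\ge\frac1\Gamma\int_0^\Gamma G(Z_{z_e}(t))\,dt$. This is the distance travelled in unit time by $\dot v=-G(v)$ from $z_e$.

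That distance can only decrease if we replace $z_e$ by $z=e^{-L}\le1/4$ and $\Gamma$ by $3/4$. It then equals
$$\frac14+\int_0^z\Big(1-\frac1{4G(v)}\Big)dv.$$
The integrand is concave and vanishes at $0$. It is at least $1/2$ at $z$, because $G(e^{-2.28})>1/2$. Thus $\rho\ge(1+z)/4$.

*Part 3.* The case $\nu=0$ is part 1. The ratio $(1-Z)/(1-Z')$ is nondecreasing, since $G(Z)\ge G(Z')$, and it starts at a value of at least $1-e^{-\ell}$. Hence $x\le(e^\Lambda-1)/(e^\ell-1)$, and so $x\le\min\{1,\Lambda/\ell\}$.

Define $\tilde\Lambda(t)$ by $s(\tilde\Lambda)=\exp(-\int_0^t\Lambda)$. The last bound in (16) gives $\tilde\Lambda\le\Lambda$. Consequently
$$\int_0^rx\,dt\le\int_0^r\min\{1/\tilde\Lambda,1/\ell\}\,\Lambda\,dt=I_\ell(\tilde\Lambda(r)).$$
At $\tilde\Lambda(r)$ we thus have $\rho\ge se^{-I_\ell}$ and $\sigma=1-s$. ∎

### A.2 Proof of Lemma 4

With $x=L-\lambda\le L$, the claim reads
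$$(1+x)e^{-x}+\rho_0x\le\rho_0(2+L).$$
The left side has derivative $\rho_0-xe^{-x}$. It is increasing if $\rho_0=1/e$, and otherwise it has a single local maximum. At $x=L$ the claim is $(1+L)e^{-L}\le2\rho_0$, which holds in each of the four ranges.

The local maximum increases with $\rho_0$. For $\rho_0=e^{-9/8}$ it is below $1.074$, while $\rho_0(2+L)>1.08$ in that range. In the last two ranges $\rho_0\le0.306$, so it is below $1.063$, while $\rho_0(2+L)\ge1.07$. ∎

### A.3 Bounds on $F_\nu$

**Convexity.** Clearly $F_\nu(\ell)$ is nonnegative, convex in $\nu$ and nonincreasing in $\ell$. It is also convex in $\ell$, because $e^{-I_\ell(\Lambda)}$ is continuously differentiable and concave in $\ell$:

- For $\ell\le\Lambda$, it equals $(C(\ell)/(1+\Lambda))^{3/4}$, where $C(\ell)=(1+\ell)^{1+1/\ell}/e=\exp\int_0^1\ln(1+v\ell)\,dv$. This $C$ is a geometric mean of affine functions, hence concave.
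- For $\ell\ge\Lambda$, it equals $e^{-c/\ell}$ with $c=-\ln s\le\ell$.

**Large $\ell$.** Since $e^{-I_\ell}\ge s^{1/\ell}$, maximizing over $s$ gives $F_\nu(\ell)=0$ when $\nu\ge1+1/\ell$. Otherwise it gives

$$F_\nu(\ell)\le1-\nu+\frac\nu{1+\ell}\Big(\frac{\nu\ell}{1+\ell}\Big)^\ell. \tag{17}$$

By convexity,

$$F_\nu(\ell)\le F_\nu(0)\,\big(1-(\nu-1)\ell\big)^+. \tag{18}$$

**The value at $\ell=0$.** We claim that
$$(1-e^{-3\Lambda/4})^2\le\tfrac98\big(1-(1+\Lambda)e^{-\Lambda}\big).$$
For $\Lambda\ge4$ the right side exceeds $1$. For $\Lambda\le4$, compare derivatives, using $(1-e^{-x})/x\le e^{-x/2+x^2/24}\le e^{-x/3}$ for $x\le4$.

The right side is at most $\frac32(1-s)$, and $se^{-I_0}=e^{-3\Lambda/4}$. Hence

$$F_\nu(0)\le\max_{\sigma\ge0}\big\{\sqrt{3\sigma/2}-\nu\sigma\big\}=\frac3{8\nu}. \tag{19}$$

**Particular values.** The derivative in $\Lambda$ of the expression defining $F_\nu$ has the sign of $e^{-I_\ell}(1+1/\max\{\Lambda,\ell\})-\nu$, which is decreasing. Suppose $\Lambda_0\ge\ell$ and $C(\ell)^{3/4}(1+\Lambda_0)^{1/4}\ge\nu\Lambda_0$. Then the maximizer is at least $\Lambda_0$, and the stationarity condition gives
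$$F_\nu(\ell)\le1-\nu+\nu e^{-3\Lambda_0/4}(1+\Lambda_0)^{-1/4}.$$

| $(\nu,\ell)$ | $(1,0)$ | $(\frac43,0)$ | $(\frac53,0)$ | $(2,0)$ | $(\frac43,\frac12)$ | $(1,1)$ |
|---|---|---|---|---|---|---|
| $\Lambda_0$ | 1.2207 | 0.8779 | 0.6834 | 0.5586 | 1.0563 | 1.715 |
| Bound on $F_\nu(\ell)$ | 0.328 | 0.2563 | 0.2098 | 0.1774 | 0.171 | 0.216 |

Linear interpolation of the first four columns gives

$$F_\nu(0)\le0.356/\nu\qquad(1\le\nu\le2). \tag{20}$$

From (17) we also get $F_{4/3}(1)\le0.112$, $F_{4/3}(2)\le0.018$, $F_{4/3}(3)=0$, $F_1(2)\le0.149$ and $F_1(3)\le0.106$. Moreover, $F_1(\ell)\le1/(2+2\ell)$ for $\ell\ge1$.

### A.4 Proof of Lemma 5

Write $z=e^{-L}$, $\gamma=e^{-\ell}$ and $d=(L-\ell)^+$, and let $d_0$ be the value of $d$ at $\gamma_0$. Put
$$\delta=1-e^{-d},\qquad m=1-\frac d{e^d-1},\qquad E=\frac{e^\ell}3,\qquad N=1+\ell+E\ge\tfrac43(1+\ell).$$
Since $\Gamma\le3/4$, we have $\sigma^0\le\delta(\ell+m)/N$. It therefore suffices to show that
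$$S=\delta\Big(1-\nu\,\frac{\ell+m}N\Big)-F_\nu(\ell)$$
has a nonnegative integral against $e^{-\ell}d\ell$ on every interval starting at $L-d_0$.

For $d\le1.5$, the Taylor series of $d/(e^d-1)$ gives
$$m\le d/2-0.08d^2,\qquad d/\delta\le k:=1+d/2+d^2/12.$$

**Case 1: $L\le1$.** Take $\nu=(4+2L)/(3L)\ge1+1/L$. Then $S=0$ for $\ell\ge L$, and we show that $S\ge0$ for $\ell<L$. Put $v=d/L$ and $q=\frac12-\frac34v+0.08v^2$. The first term of $S$ is at least
$$\frac{Lv\,(v/2+Lq)}{(1+0.6Lv)(1+L(1-v))}\ \ge\ 0.$$
By (18) and (19), it suffices that
$$16(2+L)\,v\,(v/2+Lq)-3\big(4v-1+L(1-v)\big)\big(1+L(1-v)\big)(1+0.6Lv)\ge0.$$

As a polynomial in $L$, this has cubic coefficient $-1.8v(1-v)^2\le0$. Its quadratic coefficient is $-(3-14v+22.2v^2-8.48v^3)$. The last bracket is positive: it is at least $3-14v+16.5v^2>0$ for $v\le2/3$, and it is increasing on $[2/3,1]$.

So the polynomial is concave on $[0,1]$. At $L=0$ it equals $16v^2-12v+3>0$. At $L=1$ it equals $v(6-13.8v+9.24v^2)\ge0$.

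**Case 2: $L>1$ and $d_0\le5/4$.** Take $\nu=1+1/L$. Again $S=0$ for $\ell\ge L$. For $\ell<L$, use (18), (20) and $m\le\frac18+0.3d$. They show that $S\ge0$ follows from
$$\Phi:=(1+L)\big(E-\tfrac18-0.3d\big)+\big(0.7d-\tfrac18\big)\Big(1+\frac1L\Big)-0.356\,kN\ge0.$$
For fixed $\ell$ and $L=\ell+d$, each term is concave in $d$. So it suffices to check the endpoints of $(1-\ell)^+\le d\le5/4$.

- If $d=0$ and $\ell\ge1$, then $\Phi\ge1.644E-1.212>0$.
- If $L=1$, then $k(2-d)\le2$ and $ke^{-d}\le1-0.4d$. Thus $\Phi\ge1.812e^{-d}+0.929d-1.535>0.01$.
- If $d=5/4$, then $\Phi''\ge1.2$ as a function of $\ell\ge0$. At $\ell=0.35$ we have $\Phi>0.009$ and $|\Phi'|<0.011$. Thus $\Phi>0$.

**Case 3: $5/4\le d_0\le2$.** Take $\nu=4/3$. The first term of $S$ is at least $de^{-d}/(1+\ell)$. Interpolating the bounds on $F_{4/3}$ at $\ell=0,\frac12,1,2,3$ gives
$$(1+\ell)F_{4/3}(\ell)\le c(\ell):=\min\{0.268,\ \max\{0.39-0.15\ell,\ 0.06\}\}.$$
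For $d\in[5/4,2]$ we have $de^{-d}>0.27$, so $S\ge0$ there.

Past the point $d=5/4$, put $w=\ell-(L-5/4)\le\ell$. Then $S\ge D(w)/(1+\ell)$, where $D(w)=de^{-d}-c(w)$. The function $D$ is positive while $c=0.268$, then decreasing until $w=5/4$, and negative afterwards. Moreover,
$$\int_0^\infty De^{-w}dw=\tfrac12\big(\tfrac54\big)^2e^{-5/4}-\int_0^\infty ce^{-w}dw>0.223-0.219>0.$$
Since $D$ changes sign once and $1/(1+\ell)$ is decreasing, every initial integral of $Se^{-w}$ is nonnegative.

**Case 4: $2\le d_0\le2.7$.** Take $\nu=1$. Then
$$S\ge\frac\delta4+\frac{3de^{-d}}{4(1+\ell)}-F_1(\ell).$$
Let $\hat F\ge F_1$ be the piecewise linear function through $(0,0.328)$, $(1,0.216)$, $(2,0.149)$ and $(3,0.106)$, constant afterwards.

- For $d\in[2,2.7]$, we have $S\ge0.216+0.136/(1+\ell)-\hat F(\ell)\ge0$.
- For $d\in[1,2]$, use $F_1(\ell)\le0.1+0.26/(1+\ell)$. This follows from $\hat F$ for $\ell\le2$ and from $F_1\le1/(2+2\ell)$ beyond. The resulting lower bound on $S$ is concave in $d$, and its values at $d=1$ and $d=2$ give $S\ge0.058$. With $w=\ell-(L-2)\le\ell$, this range contributes at least $0.058(1-e^{-1})>0.0366$ to $\int Se^{-w}dw$.
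- For $w\ge1$, we have $S\ge\delta/4-\hat F(w)$, and this lower bound is negative. Its integral against $e^{-w}$ over $[1,\infty)$ is at least $-e^{-1}(0.1637-0.0660)>-0.036$.

So every initial integral is nonnegative.

**Case 5: $d_0\ge2.7$.** Take $\nu=0$, so that $S=\delta-3/4$. This changes sign once, from positive to negative. Its full integral is $\gamma_0\big(1-(1+d_0)e^{-d_0}-3/4\big)>0$. ∎

## References

- Beyhaghi, H., Golrezaei, N., Paes Leme, R., Pál, M., Sivan, B. (2021). Improved revenue bounds for posted-price and second-price mechanisms. *Operations Research*. arXiv:1807.03435.
- Bubna, A., Chiplunkar, A. (2023). Prophet inequality: Order selection beats random order. *EC*.
- Chawla, S., Hartline, J., Malec, D., Sivan, B. (2010). Multi-parameter mechanism design and sequential posted pricing. *STOC*.
- Correa, J., Foncea, P., Hoeksma, R., Oosterwijk, T., Vredeveld, T. (2021). Posted price mechanisms and optimal threshold strategies for random arrivals. *Mathematics of Operations Research*.
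- Correa, J., Foncea, P., Pizarro, D., Verdugo, V. (2019). From pricing to prophets, and back! *Operations Research Letters*.
- Dughmi, S., Roughgarden, T., Yan, Q. (2011). From convex optimization to randomized mechanisms: Toward optimal combinatorial auctions. *STOC*.
- Ehsani, S., Hajiaghayi, M., Kesselheim, T., Singla, S. (2018). Prophet secretary for combinatorial auctions and matroids. *SODA*.
- Esfandiari, H., Hajiaghayi, M. (2026). Prophet secretary for matroids and XOS valuations. arXiv:2611.06891.
- Giambartolomei, G., Mallmann-Trenn, F., Saona, R. (2023). Prophet inequalities: Separating random order from order selection. Preprint.
- Harris, T. (1960). A lower bound for the critical probability in a certain percolation process. *Proceedings of the Cambridge Philosophical Society*.
- Hill, T., Kertz, R. (1982). Comparisons of stop rule and supremum expectations of i.i.d. random variables. *Annals of Probability*.
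- Kertz, R. (1986). Stop rule and supremum expectations of i.i.d. random variables: A complete comparison by conjugate duality. *Journal of Multivariate Analysis*.
- Kleinberg, R., Weinberg, S. M. (2012). Matroid prophet inequalities. *STOC*.
- Liu, A., Paes Leme, R., Pál, M., Schneider, J., Sivan, B. (2021). Variable decomposition for prophet inequalities and optimal ordering. *EC*.
- Myerson, R. (1981). Optimal auction design. *Mathematics of Operations Research*.
- Peng, B., Tang, Z. G. (2022). Order selection prophet inequality: From threshold optimization to arrival time design. *FOCS*.
- Peng, B., Tang, Z. G. (2026). Order-selection prophet inequality (almost) goes i.i.d. arXiv:2610.34892.
- Yan, Q. (2011). Mechanism design via correlation gap. *SODA*.
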